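# The prime ideal factorization of Borcherds forms at arbitrary CM points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schofer computed the average of a Borcherds lift over a cycle of points with imaginary quadratic multiplication. We compute the valuation of each individual value at each prime. The lattice, the CM field and the order are arbitrary, the prime may be 2, and the point may lie on the divisor. For maximal lattices we deduce the Bruinier–Yang and Bruinier–Kudla–Yang height conjectures, with no hypothesis on the CM cycle and no error term at bad primes.

## 1. Results

### Setting

Let $L$ be an even lattice in a rational quadratic space $(V,Q)$ of signature $(n,2)$, $n\ge1$. Let $\mathrm{Sh}$ be its GSpin Shimura variety, with symmetric domain $\mathcal D$. Let $\omega$ be the tautological bundle, with metric $\|w\|^2=-(w,\bar w)/4\pi e^{\gamma}$, where $\gamma$ is Euler's constant. Let $S_L\subset S(V(\mathbb A_f))$ be the span of the functions $\varphi_\eta=1_{\eta+\hat L}$, $\eta\in L^\vee/L$.

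Let $f=\sum_m c(m,\cdot)\mathbf q^m$ be a weakly holomorphic $S_L$-valued form of weight $1-n/2$ with rational coefficients. Its regularized theta lift is $\Phi(f)=-\log\|\psi(f)\|^2$, where the Borcherds form $\psi(f)$ is a meromorphic section of $\omega^{c(0,0)}$. Up to a power of $2\pi$, it is Schofer's $\Psi(f)^2$. We ignore roots of unity and allow rational powers of sections. The constants of modulus one in $\psi(f)$ are fixed in §5.

Let $z_0\in\mathcal D$ be any CM point. Put $P=V\cap z_0^\perp$ and $U=P^\perp$. By [Za], $U$ is a line over a CM field $E$, with maximal totally real subfield $F$. Moreover $Q|_U=\mathrm{Tr}_{F/\mathbb Q}\circ Q_F$, for a Hermitian form $Q_F$ that is negative at exactly one real place. Embed $E$ in $\mathbb C$ by its action on $V_{\mathbb C}/\mathrm{Fil}^0$.

Let $T\subset\mathrm{GSpin}(V)$ be the preimage of the norm-one torus $E^1$. The CM cycle consists of the points $z_h=[z_0,h]$, $h\in T(\mathbb A_f)$. It is called *small* if $F=\mathbb Q$, which is Schofer's case, and *big* if $P=0$.

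### Previous results

* Schofer [Sc] computed the average of $\Phi(f)$ over small cycles. Bruinier–Yang [BY] extended this to harmonic $f$, and Bruinier–Kudla–Yang [BKY] treated big cycles. These two papers conjectured matching formulas for arithmetic intersections.
* Individual values at small CM points were factored into prime ideals by Ehlen [Eh], for odd fundamental discriminants. See also [DL, Vi] for prime discriminants. Bruinier–Ehlen–Yang [BEY] proved algebraicity for general binary lattices. Bruinier–Li–Yang [BLY] treat higher Green functions at individual biquadratic CM points.
* For maximal $L$, Andreatta, Goren, Howard and Madapusi Pera proved the Bruinier–Yang conjecture when the even Clifford algebra of $L\cap U$ is a maximal order of odd discriminant [AGHM1]. They proved the Bruinier–Kudla–Yang conjecture up to undetermined rational multiples of $\log p$ at bad primes $p$ [AGHM2].
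* Guo [Gu] recently treated small cycles with conductors on certain unitary Shimura varieties.

### The factorization

For $y\in U(\mathbb A_f)$ put
$$c_U(m,y)=\sum_{\lambda\in P}c(m-Q(\lambda),\lambda+y),\qquad k(f)=c_U(0,0).$$
These are the coefficients of Schofer's contraction of $f$. Let $\mathrm{ob}_\lambda$ be the section $w\mapsto(\lambda,w)$ of $\omega^{-1}$ on $\mathcal D$. The *leading coefficient* of $\psi(f)$ at $z_h$ is
$$\psi^*(z_h,f)=\Big(\psi(f)\prod_{0\ne\lambda\in P}\mathrm{ob}_\lambda^{-c(-Q(\lambda),\lambda)}\Big)(z_h)\in\omega_{z_h}^{k(f)}.$$
Off the divisor it is the value of $\psi(f)$. It is always nonzero and algebraic, and $\Phi(z_h,f)=-\log\|\psi^*(z_h,f)\|^2$ (see §5).

Let $v$ be a place of $\bar{\mathbb Q}\subset\mathbb C$, lying above primes $\mathfrak q\mid\mathfrak p\mid p$ of $E,F,\mathbb Q$. Normalize $v$ to extend $\mathrm{ord}_{\mathfrak q}$. Put $q=\mathrm{Nm}\,\mathfrak p$ and $o(a)=\mathrm{ord}_{\mathfrak p}(a\mathfrak d)$, where $\mathfrak d$ is the different of $F$. Let $d^\times y$ be the $E_{\mathfrak q}^\times$-invariant measure on $U_{\mathfrak q}\setminus0$ for which $\mathcal O_{E_{\mathfrak q}}^\times$-orbits have volume one.

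* If $\mathfrak p$ splits in $E$, put $U'=0$, $\iota=0$ and $\mathcal K=1$.
* Otherwise, let $U'$ be the totally positive Hermitian $E$-line isometric to $U$ at exactly the finite places other than $\mathfrak p$. Let $\iota$ denote an $E$-linear isometry $U'\to U$ over the finite adeles away from $\mathfrak p$. Put
$$\mathcal K(\alpha,y)=q^{-o(Q_F(y))}\max\big(0,\ q^{o(\alpha-Q_F(y))}-q^{-1}\big).$$

For $\alpha\in F$ and $\varphi\in S(U(\mathbb A_f))$ define
$$N_{v,h}(\alpha,\varphi)=\sum_{\substack{x\in U'\\Q_F(x)=\alpha}}\int_{U_{\mathfrak q}}\varphi\big(h^{-1}(\iota x+y)\big)\,\mathcal K(\alpha,y)\,d^\times y .$$
When $\alpha=0$, first replace $\varphi$ by $\varphi-\varphi(0)\varphi_U$, where $\varphi_U=1_{\hat L\cap U(\mathbb A_f)}$.

**Theorem A.** *Let $L$, $z_0$ and $v$ be arbitrary. There are a choice of $\iota$ and valuations $v$ on the lines $\omega_{z_h}$ such that, for all $f$ and $h$,*
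$$v\big(\psi^*(z_h,f)\big)=\sum_{\alpha\in F}N_{v,h}\big(\alpha,\ c_U(-\mathrm{Tr}\,\alpha,\cdot)\big).$$

The sums are finite. The isometry $\iota$ is specialization in étale cohomology. Changing it only translates $h$. The valuation on $\omega_{z_h}$ comes from an integral model and plays no role when $k(f)=0$. In that case the theorem gives the complete prime ideal factorization of the algebraic number $\psi^*(z_h,f)$.

*Example.* Take $L=\{(a,b)\in\mathbb Z[i]^2:a\equiv b\bmod4\}$ with $Q=(|a|^2-|b|^2)/8$, and take $U=\{a=0\}$ and $f=j-744$. The value is $(j(2i)-j(i))^2$. For $\mathfrak q=(1+i)$, the terms correspond to the 24 solutions of $|a|^2+|x|^2=8$ in $\mathbb Z[i]^2$, and each integral equals $1/2$. So $v=12$, in agreement with $j(2i)-j(i)=2^33^67^2$.

### The height conjectures

Let $\mathbf E(\tau,s,\varphi)$ be the incoherent Hilbert Eisenstein series of parallel weight one attached to the standard section of $\varphi\in S(U(\mathbb A_f))$. We use no normalizing $L$-factor. The series vanishes at $s=0$. For $\alpha\gg0$, let $\kappa(\alpha,\varphi)$ be the $\alpha$-th coefficient of its derivative there. Write its constant term as
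$$\varphi(0)\,\mathrm{Nm}(\mathrm{Im}\,\tau)^{s/2}+\mathbf M(s,\varphi)\,\mathrm{Nm}(\mathrm{Im}\,\tau)^{-s/2},$$
and put $\kappa(0,\varphi)=\mathbf M'(0,\varphi)$. For general lattices this can be nonzero even when $\varphi(0)=0$. Put $\kappa(\alpha,\varphi)=0$ for other $\alpha$, and
$$\kappa_\eta(m)=\sum_{\lambda\in P}\ \sum_{\mathrm{Tr}\,\alpha=m-Q(\lambda)}\kappa\big(\alpha,\varphi_\eta(\lambda+\cdot)\big).$$

For maximal $L$ we use the integral model over $\mathbb Z$ and the special divisors $\mathcal Z(m,\eta)$ of [AGHM2]. For a metrized line bundle $\hat{\mathcal N}$, let $\mathrm{ht}(\hat{\mathcal N})$ be the average over $h$ of $[E':E]^{-1}\widehat{\deg}\,z_h^*\hat{\mathcal N}$. Here $E'\supset E$ is a number field over whose integers the $z_h$ are defined.

**Theorem B.** *Let $L$ be maximal.*

1. *For any CM cycle not meeting $\mathcal Z(m,\eta)$ in the generic fibre, the finite intersection number, normalized as in $\mathrm{ht}$, is $-\kappa_\eta(m)$.*
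2. *For any small or big CM cycle, $\mathrm{ht}(\hat\omega)=\kappa(0,\varphi_U)$. For every harmonic Maass form $f$ of weight $1-n/2$ with integral principal part,*
$$\mathrm{ht}(\hat{\mathcal Z}(f))=c^+(0,0)\,\mathrm{ht}(\hat\omega)-\mathcal L'(0,\xi f).$$

Here $\hat{\mathcal Z}(f)$ is the divisor $\sum_{m>0,\eta}c^+(-m,\eta)\mathcal Z(m,\eta)$ with Green function $\Phi(f)$. The function $\mathcal L(s,\xi f)$ is the Petersson product of the cusp form $\xi f$ against $\theta_P\otimes\mathbf E$, with $\mathbf E$ restricted to the diagonal. Part 2 is [AGHM1, Theorem A] without its hypotheses on the order, and [AGHM2, Theorem B] without its error term.

### Sources of the method

Both theorems follow from a local formula, Theorem C below. Its proof is modelled on Artin's obstruction map from the Picard group of a K3 surface to its formal Brauer group. We realize the analogue of that group as a disc inside a group isogenous to a Lubin–Tate group, and then find the radius of the disc.

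Lemma 1 is a variant of Dwork's splitting function. Conjugate-linear endomorphisms of Lubin–Tate groups are used as in [AGHM2]. Integral formulas for CM intersections on Lubin–Tate spaces appear in [Li]. The treatment of improper intersections and the embedding trick follow [AGHM1, HM, Bo1].

## 2. The local formula

In §§2–4 we assume that $L_p$ is self-dual. We use the following facts from [AGHM2, §4] and [HM, §6].

The variety $\mathrm{Sh}$ has a smooth model over $\mathbb Z_{(p)}$, carrying $\omega$ and the Kuga–Satake abelian scheme $\mathcal A$. In the formal neighbourhood of an $\bar{\mathbb F}_p$-point, $\mathcal Z(m,\eta)$ is a sum of Cartier divisors $\mathcal Z(x)$. Here $x$ runs over the special quasi-endomorphisms of norm $m$ whose prime-to-$p$ realization lies in the coset $\eta$. The branch $\mathcal Z(x)$ is the locus where $x$ is an endomorphism of $\mathcal A[p^\infty]$.

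Let $C=\mathbb C_p$, $W=W(\bar{\mathbb F}_p)$ and $K_0=W[1/p]$. Via $v$, the CM point $z=[z_0,1]$ extends to an $\mathcal O_K$-point for some finite $K/K_0$. We have $L_p\subset\mathrm{End}(T_p\mathcal A_z)$, with $y^2=Q(y)$.

Write $V_p=V^{\mathfrak p}\perp U_{\mathfrak p}$. Let $\mathcal G$ be a Lubin–Tate group for $E_{\mathfrak q}$, with character $\chi_{LT}$. Enlarge $K$. By CM reciprocity, its Galois group acts trivially on $V^{\mathfrak p}$. It acts on $U_{\mathfrak q}$ by $\chi_{LT}$ if $\mathfrak p$ splits, and by $\chi_{LT}/\bar\chi_{LT}$ otherwise. Put $D=D_{\rm cris}(V_p)$, with Frobenius $\sigma$, and $V'=D^{\sigma=1}$.

**Split case.** Identify $U_{\mathfrak q}=V_p\mathcal G$. The isocrystals of $U_{\mathfrak q}$ and $U_{\bar{\mathfrak q}}$ have slopes $\mp1/[E_{\mathfrak q}:\mathbb Q_p]$. Hence $V'=V^{\mathfrak p}$.

**Nonsplit case.** The Galois module $U_{\mathfrak q}$ is the space of conjugate-linear endomorphisms of $V_p\mathcal G$, and $Q_F(y)=by^2$ for a constant $b$. Hence $V'=V^{\mathfrak p}\perp U'_{\mathfrak p}$, where $U'_{\mathfrak p}$ is the space of conjugate-linear quasi-endomorphisms of the special fibre of $\mathcal G$, with $Q_F(x)=bx^2$.

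Since $E_{\mathfrak q}\oplus U'_{\mathfrak p}$ is the quaternion division algebra over $F_{\mathfrak p}$, the lines $U'_{\mathfrak p}$ and $U_{\mathfrak q}$ are not isometric. Their Weil indices are therefore opposite, so $V'$ has Weil index $-1$. Consequently:
$$V'\text{ contains no self-dual lattice on which }Q\text{ is integral.}\tag{1}$$

**Special quasi-endomorphisms of the reduction.** They form a positive definite space containing $P$. Its completions embed in $V_\ell$ for $\ell\ne p$, and in $V'$. Conjugation by $T(\mathbb Q)$ makes the complement of $P$ an $E$-vector space.

In the split case this complement has zero $\mathfrak p$-component, so it is zero. In the nonsplit case $D$ has slope zero, so the reduction is supersingular. At a supersingular point the special quasi-endomorphisms have dimension $n+2$ ([MP, Theorem 6.4], and [KM, Appendix] for $p=2$).

In both cases the space is therefore $P\oplus U'$, and its realizations define $\iota$. Passing from $z$ to $z_h$ changes $\mathcal A_z$ by a quasi-isogeny. This replaces $\hat L$ by $h\hat L$ and preserves $U'$ and $\iota$.

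Let $\pi$ be a uniformizer of $K$. For $x\in V'$, let $\rho(x)$ be the supremum of $v(\pi^a)$ over those $a\ge1$ for which $x$ is an endomorphism of $\mathcal A_z[p^\infty]$ modulo $\pi^a$. Put $\rho(x)=0$ if there is no such $a$.

**Theorem C.** *For $x=x^{\mathfrak p}+x_{\mathfrak p}\in V^{\mathfrak p}\oplus U'_{\mathfrak p}$,*
$$\rho(x)=\int_{U_{\mathfrak q}}1_{L_p}(x^{\mathfrak p}+y)\,\mathcal K\big(Q_F(x_{\mathfrak p}),y\big)\,d^\times y\ \in[0,\infty].$$

No relation between $L_p$ and the action of $E$ is assumed.

## 3. A lemma on Artin–Hasse exponentials

Let $\mathfrak m\subset\mathcal O_C$ and $\mathfrak m^\flat\subset\mathcal O_C^\flat$ be the maximal ideals. We use Fontaine's rings $A=W(\mathcal O_C^\flat)$ and $B=B_{\rm cris}^+$, with Frobenius $\sigma$ and the map $\theta:B\to C$. For a generator $\epsilon$ of $\mathbb Z_p(1)$ put
$$t=\log[\epsilon],\quad\mu=[\epsilon]-1,\quad\mu_1=\sigma^{-1}\mu,\quad\xi=\mu/\mu_1,\quad I=\bigcup_{a\in\mathfrak m^\flat}[a]A .$$
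The map $\zeta\mapsto\log[\zeta]$ is an isomorphism of Banach spaces $1+\mathfrak m^\flat\to B^{\sigma=p}$. Define
$$\chi:(t^{-1}B)^{\sigma=1}\to1+\mathfrak m,\qquad\chi(t^{-1}\log[\zeta])=\zeta^\sharp.$$
Its kernel is $\mathbb Z_p$.

For $w\in\mu^{-1}A$ put
$$g_w(X)=\exp\sum_{j\ge0}\theta(t\,\sigma^jw)X^{p^j}.$$
We have $\theta(t\sigma^jw)=p^{-j}\theta\sigma^j(\mu w)$. So if $\mu w=\sum p^i[b_i]$, then
$$g_w=\prod_i\mathrm{AH}(b_i^\sharp X)^{p^i}\in1+X\mathcal O_C[[X]],$$
where $\mathrm{AH}$ is the Artin–Hasse series. The definition also gives
$$g_{w+w'}=g_wg_{w'},\qquad g_{[a]w}(X)=g_w(a^\sharp X),\qquad g_{\sigma^{-1}w}(X)=g_w(X^p).\tag{2}$$

If $w\in\mu^{-1}I$, then $g_w$ converges on a disc of radius greater than one, and we put $\delta(w)=g_w(1)$. By (2), $\delta$ kills $(\sigma-1)(\mu_1^{-1}I)$. For such $w$ the series $S(w)=\sum_{j\ge0}\sigma^jw$ converges in $t^{-1}B$, because the $p$-adic valuation of $[a]^{p^j}$ in $A_{\rm cris}$ grows exponentially.

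**Lemma 1.** *Let $w\in\mu^{-1}I$.*

(a) *If $\delta(w)=1$, then $S(w)\in\mu_1^{-1}I$.*

(b) *For $s\in(t^{-1}B)^{\sigma=1}$, we have $\chi(s)=\delta(w)$ if and only if $s-S(w)\in\mu_1^{-1}A$.*

*Proof.* (a) Write $w=[a]b/\mu$ with $0\ne a\in\mathfrak m^\flat$. Since $\delta(w)\equiv1+a^\sharp\theta(b)\bmod(a^\sharp)^2$, we can write $b=[a]b_1+\xi b_2$. Put $m_0=[a]b_2/\mu_1$. Then $w+(\sigma-1)m_0$ lies in $[a^2]\mu^{-1}A$ and in $\ker\delta$. Iterating gives $w=(1-\sigma)m$ with $m\in[a]\mu_1^{-1}A$. Hence $S(w)=m$.

(b) The equation $b-\xi\sigma^{-1}b=\mu w$ is solvable modulo $p$, since $C^\flat$ is algebraically closed. By successive approximation it is solvable in $A$. Then $m=\sigma^{-1}(b/\mu)\in\mu_1^{-1}A$ solves $(\sigma-1)m=w$. Such an $m$ is unique modulo $W(C^\flat)^{\sigma=1}=\mathbb Z_p$.

The element $s_0=m+S(w)=\lim\sigma^jm$ is $\sigma$-invariant. It suffices to show that the homomorphism $\Delta(w)=\chi(s_0)/\delta(w)$ is trivial.

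Both $\chi(s_0)$ and $\delta(w)$ have logarithm $\theta(tS(w))$, so $\Delta(w)$ is a root of unity. By (a), $\Delta$ kills $\ker\delta$. The values $\delta([a]/\mu)=\mathrm{AH}(a^\sharp)$ exhaust the divisible group $1+\mathfrak m$. So it suffices to bound the order of $\Delta([a]/\mu)$ independently of $a$.

Let $J$ be the ideal of Witt vectors whose components all lie in $(\epsilon^{1/p}-1)$. Since $\xi\equiv p\bmod J$, for $w=[a]/\mu$ we get
$$b\in\sum_{i\ge0}p^i[a^{1/p^i}]+J.$$
The union of the sets $p^{-j}\sigma^jJ$ is bounded in $B$, because $p^{-j}[\epsilon^{1/p}-1]^{p^j}$ is bounded. Moreover
$$ts_0=\lim_j\sigma^j(t/\mu)\,p^{-j}\sigma^jb,\qquad\sigma^j(t/\mu)\to1,\qquad\sum_{i\in\mathbb Z}p^i[a^{1/p^i}]=\log[\mathrm{AH}(a)].$$
So $ts_0-\log[\mathrm{AH}(a)]$ lies in a bounded set independent of $a$. Hence a fixed power of $\chi(s_0)/\mathrm{AH}(a)^\sharp$ is $1$ modulo $p$. Since $\mathrm{AH}(a)^\sharp\equiv\mathrm{AH}(a^\sharp)\bmod p$, the order of $\Delta([a]/\mu)$ is bounded. ∎

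## 4. Proof of Theorem C

In this section write $L,V$ for $L_p,V_p$. We extend $\chi$, $g$, $\delta$ and $S$ coordinatewise, using a basis of $L$.

### Step 1. Breuil–Kisin modules

Let $\mathfrak M$ be the Breuil–Kisin module of $L$ over $W[[u]]$, and let $\mathcal E$ be the Eisenstein polynomial of $\pi$. Put $M=\mathfrak M\otimes A$, via the faithfully flat map $u\mapsto[\pi^\flat]$. We use the following standard facts ([Ki, §1.2], [BMS, §4]).

The module $\mathfrak M$ is self-dual, and $\mathfrak M_0=\mathfrak M/u$ is a lattice in $D$. Inside $V\otimes B_{\rm cris}$,
$$M[1/\mu_1]=L\otimes A[1/\mu_1],\qquad\sigma M\otimes_AB=D\otimes_{K_0}B .$$
The second equality comes from the Frobenius-equivariant section of reduction modulo $u$. Thus, for $m\in\mathfrak M$ with image $\bar m\in\mathfrak M_0$,
$$\sigma^jm-\sigma^j\bar m\to0\quad\text{in }D\otimes B.\tag{3}$$
For $w\in I(M+\sigma M)$, the series $\sigma S(w)$ converges in $D\otimes B$. It maps to $0$ under $B\to K_0$.

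By Lau's theorem ([La], in the form [KM, Theorem 1.12]), which holds for all $p$, the endomorphisms of $\mathcal A_z[p^\infty]$ modulo $\pi^a$ are the Frobenius-equivariant endomorphisms of its Breuil–Kisin module modulo $u^a$. The module $\mathfrak M$ is a direct summand of the endomorphism module. Indeed, the relation $mm'+m'm=(m,m')$ and self-duality show that the inclusion stays injective modulo $(p,u)$. Frobenius-invariant lifts to $K_0[u]/u^a$ exist and are unique. Therefore
$$\rho(x)\ge v(\pi^a)\iff x=\bar m\text{ for some }m\in\mathfrak M\text{ with }(\sigma-1)m\in u^a\mathfrak M[1/\mathcal E].\tag{4}$$
In particular $\Lambda:=\{\rho>0\}$ equals $\mathfrak M_0^{\sigma=1}$. The form $Q$ is integral on $\Lambda$.

Put $\Xi=D\otimes B_{\rm dR}^+$. Then $t\Xi\subset V\otimes B^+_{\rm dR}$, and $\mathfrak h=\theta(t\Xi)$ is the Hodge–Tate line. This is the line in $U_{\mathfrak q}\otimes_{\mathbb Q_p}C$ on which $E$ acts through $E\subset C$.

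Since $\bigcap_{j\ge1}\ker(\theta\sigma^j)=\mu_1A$ [BMS, Lemma 3.23], an element $b\in A[1/\mu_1]$ lies in $A$ as soon as $\sigma^jb\in B^+_{\rm dR}$ for all $j\ge1$. Also $\sigma^jM$ spans $\Xi$ for every $j\ge1$. Applying this to coordinates in bases of $L$ and of $M$ gives
$$M=\{m\in L\otimes\mu_1^{-1}A:\ \sigma^jm\in\Xi\text{ for all }j\ge1\}.\tag{5}$$

Put $M^+=M+\sigma M$. By (5), the map $\mathrm{res}:M^+\to\mathfrak h$, $w\mapsto\theta(tw)$, has kernel $M$. Its image is nonzero and finitely generated, so $M^+/M\cong\mathcal O_C$.

Likewise put $\mathfrak M^+=\mathfrak M+W[[u]]\sigma\mathfrak M$. Then $\mathfrak M^+/\mathfrak M$ is a rank one $\mathcal O_K$-submodule of $\mathcal E^{-1}\mathfrak M/\mathfrak M$. It is saturated. Otherwise $\mathfrak M^+\subset\mathfrak M+u\mathcal E^{-1}\mathfrak M$, and $\sigma$ would preserve the self-dual lattice $\mathfrak M_0$. That contradicts the slopes in the split case, and (1) in the nonsplit case.

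### Step 2. A disc in a formal group

In the nonsplit case, identify $U_{\mathfrak q}$ with $V_p\mathcal G$ as an $E_{\mathfrak q}$-line, by evaluation at a fixed nonzero $t_0\in V_p\mathcal G$. In both cases, let $G/\mathcal O_C$ be the one-dimensional formal group isogenous to $\mathcal G$ with Tate module $L_{\mathfrak q}:=L\cap U_{\mathfrak q}$.

By [Fa] and [SW, §§4–5], its generic fibre and its universal cover $\tilde G=\varprojlim_pG(\mathcal O_C)$ are
$$G=\{g\in L_{\mathfrak q}\otimes(1+\mathfrak m):\log g\in\mathfrak h\},\qquad\tilde G=\{s\in U_{\mathfrak q}\otimes(t^{-1}B)^{\sigma=1}:\theta(ts)\in\mathfrak h\}.$$
The first is an equality of analytic groups. The projection $\tilde G\to G$ is $\chi$. Quasi-endomorphisms of the special fibre act on $\tilde G$ through their crystalline realizations. In particular, in the nonsplit case the element $x_{\mathfrak p}\in\tilde G$ is the image of $t_0$ under the quasi-endomorphism $x_{\mathfrak p}$.

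Fix a coordinate on $G$, and write $v(g)$ for its valuation at $g$. For $w\in M^+$, all coefficients of $\log g_w$ lie in $\mathfrak h$. Since $L_{\mathfrak q}$ is saturated in $L$, the series $g_w$ maps the open unit disc analytically to $G$. In our coordinate it belongs to $X\mathcal O_C[[X]]$, and its linear coefficient corresponds to $\mathrm{res}(w)$.

*Claim. If $e$ generates $M^+/M$, then $g_e$ takes the identity value only at $X=0$.*

Suppose $\delta([a]e)$ is trivial with $0\ne a\in\mathfrak m^\flat$. By Lemma 1(a) and (5), $m=S([a]e)$ lies in $IM$. It satisfies $m=\sigma m+[a]e$. Since $[b]M^+\cap M=[b]M$, the inclusion $m\in[b]M$ implies $m\in[b^p]M$ or $m\in[a]M$. Iterating gives $m\in[a]M$. Applying $\mathrm{res}$ now gives $a^\sharp\mathrm{res}(e)\in(a^\sharp)^p\,\mathrm{res}(M^+)$, which is absurd. This proves the claim.

Let $r\ge0$ be the valuation of the linear coefficient of $g_e$. It does not depend on the generator $e$. By the Newton polygon,
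$$v(g_e(X))=r+v(X),\quad\text{and }g_e\text{ maps the open unit disc onto }\{v>r\}.\tag{6}$$
Every $w\in M^+$ is a sum of two generators. So $g_w$ also maps the open unit disc into the subgroup $\{v>r\}$.

### Step 3. Lifting lengths

For $x\in V'$, put $\beta(x)=v(\chi(x))$ if $\chi(x)\in G$, and $\beta(x)=0$ otherwise. We show that
$$\rho(x)=\max(0,\beta(x)-r).\tag{7}$$

Suppose $\rho(x)\ge v(\pi^a)$ with $a\ge1$, and take $m$ as in (4). By saturatedness, $w=(\sigma-1)m$ equals $u^aw'$ with $w'\in\mathfrak M^+$. By (3), $x=m+S(w)$. So Lemma 1(b) gives $\chi(x)=g_{w'}(\pi^a)$. If this holds for all $a$, then $\beta(x)=\infty$.

Otherwise take $a$ maximal. Then $w'$ generates $\mathfrak M^+/\mathfrak M$. For if $w'\in m_1+u\mathfrak M^+$ with $m_1\in\mathfrak M$, then $m+u^am_1$ satisfies (4) for $a+1$. By (6), $\beta(x)=r+\rho(x)$.

Conversely, suppose $\beta(x)>r$. By (6), $\chi(x)=\delta(w)$ for some $w\in IM^+$. By Lemma 1(b) and (5), $x-S(w)\in M$. Apply $\sigma$ and reduce along $B\to K_0$. This gives $x\in\sigma\mathfrak M_0$, so $x\in\Lambda$. This proves (7).

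### Step 4. An integral for $\beta$

Let $H=[E_{\mathfrak q}:\mathbb Q_p]$ be the height of $G$. For $s=(s_j)\in\tilde G$ put $\nu(s)=\lim p^{jH}v(s_j)$. The sequence is constant once $v(s_j)$ falls below a fixed positive bound. An endomorphism $b$ of the special fibre is a power series starting in degree $\deg b$. Hence $\nu(bs)=\deg(b)\,\nu(s)$, and the same holds for quasi-isogenies.

Suppose $s_0\ne0$. By Weierstrass preparation, $v(s_0)$ is the sum of the valuations of the $p^{jH}$ roots of $[p^j](X)=s_0$. These valuations tend to zero uniformly as $j\to\infty$. With $\mathrm{vol}(L_{\mathfrak q},dy)=1$ we obtain
$$v(s_0)=\int_{L_{\mathfrak q}}\nu(s-y)\,dy.$$

The measure $\nu(y)dy$ on $U_{\mathfrak q}\setminus0$ is $E_{\mathfrak q}^\times$-invariant. Its mass on $p^{-1}L_{\mathfrak q}\setminus L_{\mathfrak q}$ is $\sum_{0\ne\zeta\in G[p]}v(\zeta)=v(p)$. Hence $\nu(y)dy=d^\times y$. In particular the last display also holds when $s_0=0$, with both sides infinite.

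Now $\chi(x)\in G$ exactly when $x^{\mathfrak p}+y\in L$ for some $y\in U_{\mathfrak q}$. In that case $\chi(x)=\chi(x_{\mathfrak p}-y)$. Therefore
$$\beta(x)=\int_{U_{\mathfrak q}}1_L(x^{\mathfrak p}+y)\,\nu(x_{\mathfrak p}-y)\,dy.\tag{8}$$

In the nonsplit case write $y(t_0)=at_0$. Then $x_{\mathfrak p}-y\in\tilde G$ is the image of $t_0$ under the quaternion $x_{\mathfrak p}-a$. Its reduced norm is $a\bar a-x_{\mathfrak p}^2=y^2-x_{\mathfrak p}^2$. Since $\deg=|\mathrm{Nrd}|_{\mathfrak p}^{-1}$, there is a constant $\nu_0>0$ with
$$\nu(x_{\mathfrak p}-y)=\nu_0\,q^{o(Q_F(x_{\mathfrak p})-Q_F(y))}.\tag{9}$$

### Step 5. The radius in the split case

Suppose $r>0$. Then the logarithm of $G$ is bounded on $\{v>r\}$. So for $m\in\mathfrak M$ the coefficients $\theta(t\sigma^jm)$ of $\log g_m$ are bounded. By (3), $\theta(t\sigma^jd)$ is bounded in $j$ for every $d\in D$.

But the isocrystal of $U_{\mathfrak q}$ is spanned by vectors with $\sigma^Hd=p^{-1}d$, and $\theta(td)\ne0$ for one of them. This is a contradiction. Hence $r=0$, and (7) and (8) give the theorem in the split case.

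### Step 6. The radius in the nonsplit case

We first show that
$$\beta(x)\ge r\quad\text{for all }x\in\Lambda^\vee.\tag{10}$$

Since $D$ has slope zero, $\sum_{i\ge0}\sigma^i\mathfrak M_0=\Lambda'\otimes W$ for a lattice $\Lambda'\subset V'$. Dualizing gives $\Lambda'^\vee\subset\Lambda$, so $\Lambda^\vee\subset\Lambda'$. We may thus write $x=\sum_{i=0}^l\sigma^i\bar m_i$ with $m_i\in\mathfrak M$. Put
$$m=\sum_i\sigma^{i-l}m_i\in L\otimes\mu_1^{-1}A,\qquad w=(\sigma-1)m .$$

The element $\sigma^lw$ lies in $(\mathcal E\cdot\sigma\mathcal E\cdots\sigma^l\mathcal E)^{-1}\mathfrak M$. It vanishes at $u=0$, because $\sigma x=x$. Since $\mu_1\xi\,\sigma(\xi)\cdots\sigma^l(\xi)=\sigma^l\mu$, it follows that $w\in L\otimes\mu^{-1}I$. So $g_w$ maps a disc of radius greater than one to $G$. By (3) and Lemma 1(b), $\chi(x)=g_w(1)$.

By (2), $g_w(X)$ is the sum in $G$ of the series $g_{(\sigma-1)m_i}(X^{p^{l-i}})$. It therefore maps the open unit disc into $\{v>r\}$. So all its coefficients have valuation at least $r$, which proves (10).

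Next give $\mathbb H=U'_{\mathfrak p}\oplus U_{\mathfrak q}$ the form $Q_F(x_{\mathfrak p})-Q_F(y)$. This form is anisotropic. It is therefore isometric to the reduced norm of the quaternion division algebra, divided by a generator of $\mathfrak d$. So the subsets $\mathbb H_j$ on which the form has $o\ge j$ are lattices, and $\mathbb H_0^\vee=\mathbb H_{-1}$ for the trace form to $\mathbb Q_p$. Put
$$\Lambda_j=\{x\in V':\ x^{\mathfrak p}+y\in L\text{ and }(x_{\mathfrak p},y)\in\mathbb H_j\text{ for some }y\}.$$

The diagonal copy $Y$ of $U_{\mathfrak q}$ in $V\perp\mathbb H$ is totally isotropic, and $Y^\perp/Y=V'$. The lattice $\Lambda_j$ is the image of $(L\oplus\mathbb H_j)\cap Y^\perp$. This operation commutes with duality, so $\Lambda_0^\vee=\Lambda_{-1}$. Also $Q$ is integral on $\Lambda_0$. By (1) there exists $x_1\in\Lambda_{-1}\setminus\Lambda_0$.

By (8), (9) and the ultrametric inequality, $\beta$ takes on $\Lambda_j\setminus\Lambda_{j+1}$ the value
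$$R(j)=\nu_0\int_{L_{\mathfrak q}}\min\big(q^j,\ q^{o(Q_F(y))}\big)\,dy .$$
This is strictly increasing in $j$.

If $r<R(-1)$, then (7) gives $\Lambda_{-1}\subset\Lambda$. Then $\Lambda_{-1}$ is integral and contains its dual, contradicting (1). So $r\ge R(-1)$, and (7) gives $\Lambda\subset\Lambda_0$. Hence $x_1\in\Lambda^\vee$, and (10) gives $R(-1)\ge r$.

Thus $r=R(-1)$. For $x\in\Lambda_j\setminus\Lambda_{j+1}$, formula (7) becomes
$$\rho(x)=\nu_0\int_{L_{\mathfrak q}}\max\Big(0,\ \min\big(q^j,q^{o(Q_F(y))}\big)-q^{-1}\Big)dy .$$
This is the integral in Theorem C, since $\nu_0\,dy=q^{-o(Q_F(y))}d^\times y$. If $x$ lies in no $\Lambda_j$, both sides are $0$. If it lies in all of them, both sides are infinite. ∎

## 5. Proof of Theorem A

### Intersection numbers

Suppose $L_p$ is self-dual. Let $i_{v,h}(m,\eta)$ be the sum of the valuations at $z_h$ of the equations of those branches of $\mathcal Z(m,\eta)$ that do not contain $z_h$. The branches are indexed by vectors $\lambda+x\in P\oplus U'$, and Theorem C gives
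$$i_{v,h}(m,\eta)=\sum_{\lambda\in P}\ \sum_{\mathrm{Tr}\,\alpha=m-Q(\lambda)}N_{v,h}\big(\alpha,\varphi_\eta(\lambda+\cdot)\big).\tag{11}$$
Indeed, the omitted branches are those with $x=0$ and $\lambda\in\eta+L$. For these $\varphi_\eta(\lambda+\cdot)=\varphi_U$, and $N_{v,h}(0,\varphi_U)=0$ by definition. For all other $\lambda$, the function $\varphi_\eta(\lambda+\cdot)$ vanishes at $0$.

Formula (11) also holds for maximal $L$. In that case [AGHM2, §4] defines the model using a lattice $L^\diamond\supset L$ that is self-dual at $p$. The bundle $\omega$ is a pullback. The branch of $x$ is the pullback of the branch of $x+\lambda'$, where $\lambda'\perp V$ and $\eta+\lambda'\in L^\diamond_p$. Since $1_{L_p^\diamond}(\lambda'+\cdot)=1_{\eta+L_p}$ on $V_p$, Theorem C gives the same integral.

### Leading coefficients

The definition of $\psi^*$ makes sense at every complex point. We record three properties, essentially contained in [AGHM1, HM].

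(a) *Its formation commutes with $\mathrm{Aut}(\mathbb C)$.* The section $\mathrm{ob}_\lambda$ pairs $\omega$ with the horizontal extension of the de Rham class of the special endomorphism $\lambda$. This description is algebraic.

(b) *We have $\Phi(z,f)=-\log\|\psi^*(z,f)\|^2$.* By the proof of [Bo1, Theorem 6.2], near $z$ the lift is a continuous function plus
$$\sum_{0\ne\lambda\in P}c(-Q(\lambda),\lambda)\ \mathrm{CT}_{s=0}\int_1^\infty\exp\big(-e^{-\gamma}\|\mathrm{ob}_\lambda\|^2y\big)\,y^{-s-1}dy.$$
Each constant term is $0$ at $z$. Off the divisor it is $-\log\|\mathrm{ob}_\lambda\|^2$ plus a quantity tending to $0$ at $z$. This proves (b). The same argument applies to the Green function of a harmonic $f$.

(c) *If an integral branch with equation $\phi_\lambda$ contains $z_h$, then $(\phi_\lambda/\mathrm{ob}_\lambda)(z_h)$ generates the integral fibre of $\omega$.* By Grothendieck–Messing theory, $\mathrm{ob}_\lambda\bmod\phi_\lambda^2$ is the obstruction to deforming $\lambda$ to first order. It therefore generates $\omega^{-1}\otimes(\phi_\lambda)/(\phi_\lambda^2)$ [HM, §6].

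### The self-dual case

By [HM, Theorem A], after multiplying $f$ by a positive integer, $\psi(f)$ can be chosen rational over $\mathbb Q$, with divisor $\sum c(-m,\eta)\mathcal Z(m,\eta)$ on the integral model at all primes where $L$ is maximal. If $\mathrm{Sh}$ is geometrically connected, this section is unique up to sign, and it is our normalization.

If moreover $L_p$ is self-dual, (c) gives
$$v(\psi^*(z_h,f))=\sum_{m>0,\eta}c(-m,\eta)\,i_{v,h}(m,\eta).$$
By (11) this is Theorem A, because the missing terms with $m=0$ vanish. To see this, note that $\varphi_0$ restricts to $\varphi_U$, while $\varphi_\eta$ vanishes on $U_{\mathfrak q}$ for $\eta\ne0$.

### Arbitrary lattices

**Lemma 2.** *Given $L$ and $p$, there is an even lattice $L^\diamond$ of signature $(n^\diamond,2)$ with the following properties. It is self-dual at $p$, it satisfies $L^\diamond\cap V=L$, and its Shimura variety is geometrically connected. Every $f$ is the contraction*
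$$f(\tau,x)=\sum_{\lambda\in V^\perp}f^\diamond(\tau,x+\lambda)\,\mathbf q^{Q(\lambda)}$$
*of a weakly holomorphic form $f^\diamond$ for $L^\diamond$ with rational coefficients.*

*Proof.* Embed $L$ primitively in an even unimodular lattice $L_1$ with positive definite complement $\Gamma$. Choose distinct primes $\ell,\ell'\ne p$. Let $L_2$ equal $L_\ell\oplus\ell^i\Gamma_\ell$ at $\ell$, and $L_1$ elsewhere. Put $L^\diamond=L_2\perp\ell'^{\,i}E_8$. This lattice splits off a hyperbolic plane at every prime. So the spinor norm maps its level group onto $\hat{\mathbb Z}^\times$, which gives connectedness.

For each $\eta$ choose $\lambda_\eta\in\Gamma^\vee$ with $\eta+\lambda_\eta\in L_1$. The projection of $L^\diamond$ to $V^\perp$ lies in $\ell^i\Gamma^\vee\perp\ell'^{\,i}E_8$. Hence, as $i\to\infty$, the contraction of $\mathbf q^{-Q(\lambda_\eta)}\varphi_{\eta+\lambda_\eta}$ tends to $\varphi_\eta$, uniformly for $\mathrm{Im}\,\tau\ge1/2$.

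For large $i$, contraction $S_{L^\diamond}\to S_L$ is therefore surjective at each point of the fundamental domain. By equivariance it is surjective at every $\tau$. It is thus a surjection of algebraic vector bundles on an affine modular curve of suitable level. Taking global sections, and then invariants under the finite covering group, gives surjectivity on weakly holomorphic forms. Both spaces of forms have bases with rational coefficients [Mc], so the map is surjective over $\mathbb Q$. ∎

With $f^\diamond$ as in the lemma, put
$$\psi'=\Big(\psi(f^\diamond)\prod_{0\ne\lambda\in V^\perp}\mathrm{ob}_\lambda^{-c^\diamond(-Q(\lambda),\lambda)}\Big)\Big|_{\mathrm{Sh}} .$$
On $\mathcal D$ we have $\mathrm{ob}_{x+\lambda}=\mathrm{ob}_x$ for $x\in V$ and $\lambda\in V^\perp$. So the leading coefficient of $\psi'$ at each point $z$ is $\psi^*(z,f^\diamond)$. The theta kernel factors, so $\Phi(z,f^\diamond)=\Phi(z,f)$. By (b), $\psi'$ is a Borcherds form for $f$.

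If $\mathrm{Sh}$ is geometrically connected, then $\psi'/\psi(f)$ is a constant of modulus one. It is rational by (a), so it is $\pm1$. The data $U$, $T$, $c_U$ and $\varphi_U$ are the same for $(L,f)$ and $(L^\diamond,f^\diamond)$. Theorem A thus follows from the self-dual case.

If $\mathrm{Sh}$ is not geometrically connected, fix one $L^\diamond$ and one linear choice $f\mapsto f^\diamond$. Normalize the constants of modulus one by setting $\psi(f)=\psi'$. Theorem A at every prime then follows from the connected case applied to $L^\diamond$. ∎

## 6. Proof of Theorem B

**Proposition 3.** *Suppose $\alpha\gg0$, or $\alpha=0$ and $\varphi(0)=0$. Choose one $v$ above each prime $\mathfrak q$ of $E$. Then*
$$\sum_{\mathfrak q}\log\mathrm{Nm}\,\mathfrak q\cdot\operatorname{avg}_hN_{v,h}(\alpha,\varphi)=-\kappa(\alpha,\varphi).$$

With Theorem A and the product formula, this also recovers the averaged formulas of [Sc] and [BKY] for weakly holomorphic $f$ with $k(f)=0$.

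*Proof.* We may assume that $\varphi$ is factorizable. The local factor at $\mathfrak p$ of the $\alpha$-th coefficient of $\mathbf E$ (of $\mathbf M$, if $\alpha=0$) is
$$W_\alpha(s,\varphi_{\mathfrak p})=\gamma_{\mathfrak p}\int_{F_{\mathfrak p}}\int_{U_{\mathfrak p}}\varphi_{\mathfrak p}(y)\,\mathbf e_p\big(\mathrm{Tr}\,b(Q_F(y)-\alpha)\big)\,dy\,\max(1,|b|)^{-s}\,db .$$
Here $\gamma_{\mathfrak p}$ is the Weil index and $\mathbf e_p$ is the standard character. With $X=q^{-s}$ we have $\max(1,|b|)^{-s}=(1-X)\sum_{j\ge0}X^j1_{\mathfrak p^{-j}}(b)$. Hence, for a constant $C_{\mathfrak p}>0$ depending on the measures,
$$W_\alpha=\gamma_{\mathfrak p}C_{\mathfrak p}(1-X)\sum_{j\ge0}a_jX^j,\qquad a_j=q^j\int_{o(Q_F(y)-\alpha)\ge j}\varphi_{\mathfrak p}(y)\,dy.$$

For nonsplit $\mathfrak p$, take $dy=q^{-o(Q_F(y))}d^\times y$ in $a_j$. Then $C_{\mathfrak p}$ is the same for $U_{\mathfrak p}$ and $U'_{\mathfrak p}$, while $\gamma_{\mathfrak p}$ changes sign. If $Q_F\ne\alpha$ on the support of $\varphi_{\mathfrak p}$, then almost all $a_j$ vanish, and
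$$\sum_ja_j=\frac q{q-1}J,\qquad J=\int\varphi_{\mathfrak p}(y)\,\mathcal K(\alpha,y)\,d^\times y .$$
Let $e$ be the ramification index of $\mathfrak q/\mathfrak p$, so that $\log\mathrm{Nm}\,\mathfrak q=(2/e)\log q$.

*Case $\alpha\gg0$.* By incoherence, some nonsplit $U_{\mathfrak p}$ does not represent $\alpha$. Then $N_{v,h}(\alpha,\varphi)=0$ for $v\nmid\mathfrak p$.

Choose $\varphi'\in S(U'_{\mathfrak p})$ equal to $1$ on $\{Q_F=\alpha\}$. Norms of units have index $e$ in the units of $F_{\mathfrak p}$, so the $a_j$ of $\varphi'$ equal $eq/(q-1)$ for large $j$. Therefore
$$W_\alpha(s,\varphi_{\mathfrak p})/W_\alpha(s,\varphi')=-sJ\log q/e+O(s^2).$$
By the Siegel–Weil formula for $U'$, the coherent series attached to $\varphi'\otimes\varphi^{\mathfrak p}$ has, at $s=0$, the $\alpha$-th coefficient
$$2\operatorname{avg}_h\sum_{x\in U',\,Q_F(x)=\alpha}\varphi^{\mathfrak p}(h^{-1}\iota x).$$
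Multiplying the last two displays proves this case.

*Case $\alpha=0$.* By linearity we may assume $\varphi_{\mathfrak p}(0)=0$ for some $\mathfrak p$. Again only places above $\mathfrak p$ contribute.

Let $\varphi^\circ$ be the characteristic function of an $\mathcal O_E$-stable lattice in $U_{\mathfrak p}$. Since $\mathbf E$ vanishes at $s=0$, we have $\mathbf M(0,\varphi^\circ\otimes\varphi^{\mathfrak p})=-\varphi^{\mathfrak p}(0)$. So $-\kappa(0,\varphi)$ is $\varphi^{\mathfrak p}(0)$ times the derivative at $0$ of the ratio $W_0(s,\varphi_{\mathfrak p})/W_0(s,\varphi^\circ)$, provided this ratio vanishes at $0$.

If $\mathfrak p$ is nonsplit, the $a_j$ of $\varphi^\circ$ are eventually periodic, with mean $eq/(2(q-1))$. The ratio is $2sJ\log q/e+O(s^2)$, as required.

If $\mathfrak p$ splits, write $Q_F=y_1y_2$. There is a constant $b>0$ such that the $a_j$ of $\varphi^\circ$ are $bj+O(1)$, while those of $\varphi_{\mathfrak p}$ eventually equal $b(J_{\mathfrak q}+J_{\bar{\mathfrak q}})$. Here $J_{\mathfrak q}=\int_{U_{\mathfrak q}}\varphi_{\mathfrak p}\,d^\times y$. The ratio is $s(J_{\mathfrak q}+J_{\bar{\mathfrak q}})\log q+O(s^2)$, as required. ∎

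**Proof of part 1.** The group $\mathrm{Gal}(\bar{\mathbb Q}/E)$ permutes the $z_h$ by translating $h$. So the finite intersection number is
$$\sum_{\mathfrak q}\log\mathrm{Nm}\,\mathfrak q\cdot\operatorname{avg}_hi_{v,h}(m,\eta).$$
Now apply (11) and Proposition 3.

**Proof of part 2.** We use the archimedean theorems of [BY] and [BKY], in the normalization of [AGHM1, AGHM2]. They state that $[F:\mathbb Q]$ times the average of $\Phi(f)$, over all conjugates over $\mathbb Q$ of the $z_h$, equals
$$\sum_{m\ge0,\eta}c^+(-m,\eta)\,\kappa_\eta(m)-\mathcal L'(0,\xi f).\tag{12}$$
Since $L$ is maximal, $c^+(0,\eta)=0$ for $\eta\ne0$.

Put $k(f)=\sum_{\lambda\in P}c^+(-Q(\lambda),\lambda)$. The leading coefficient of the canonical section of $\hat{\mathcal Z}(f)$ is a nonzero vector in the fibre of $\hat{\mathcal Z}(f)\otimes\hat\omega^{k(f)-c^+(0,0)}$. We compute the height of this bundle using that vector.

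By (a) and (b), the archimedean contribution is (12). By (c), (11) and Proposition 3, the finite contribution is
$$-\sum_{m>0,\eta}c^+(-m,\eta)\,\kappa_\eta(m)+\big(k(f)-c^+(0,0)\big)\kappa(0,\varphi_U).$$
Adding the two gives
$$\mathrm{ht}(\hat{\mathcal Z}(f))-c^+(0,0)\,\mathrm{ht}(\hat\omega)+\mathcal L'(0,\xi f)=k(f)\big(\kappa(0,\varphi_U)-\mathrm{ht}(\hat\omega)\big).$$

For weakly holomorphic $f$ with rational coefficients, the left side vanishes by [HM, Theorem A]. It remains to find such an $f$ with $k(f)\ne0$.

If there were none, [Mc] and Borcherds' modularity criterion [Bo2, Theorem 3.1] would make the series $\sum_{\lambda\in P\cap(\eta+L)}\mathbf q^{Q(\lambda)}$ the components of a modular form of weight $1+n/2$. But the component $\eta=0$ is a nonzero theta series of weight $\frac12\dim P\le n/2$, a contradiction. Hence $\mathrm{ht}(\hat\omega)=\kappa(0,\varphi_U)$, and the formula follows for every $f$. ∎
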